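\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\rev}{\mathrm{rev}}

\title{Short Proofs of Independence for Iterated Whitehead Doubles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theorem stated by Pinz\'on-Caicedo says that the iterated Whitehead doubles $D^{r_i}(T_{p_i,q_i})$ are independent in smooth concordance whenever the products $p_iq_i$ more than double at each step. We show that a cobordism needed in her proof does not exist in general for $r_i\ge2$. We do not recover the statement in full. We give a short proof of it for arbitrary $r_i$ under an inexplicit growth condition, and under explicit conditions when $r_i$ is constant. The same tools show that $D(K),D^2(K),D^3(K),\dots$ are independent for every nontrivial strongly quasipositive knot $K$.
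\end{abstract}

\maketitle

\section{Introduction}

Let $P\sqcup\eta\subset S^3$ be a link with $\eta$ unknotted. Tying the solid torus $S^3\setminus N(\eta)$ into a knot $K$, without twisting, carries $P$ to the satellite $P(K)$. The Whitehead link with a positive clasp gives the Whitehead double $D(K)$, and $r$ repetitions give $D^r(K)$. These knots have trivial Alexander polynomial, so they are topologically slice by Freedman's work \cite{Fr}. Much less is known about their classes in the smooth concordance group $\C$. Kirby's list \cite[Problem 1.38]{Ki} asks whether $D(K)$ can be slice when $K$ is not. We consider a related question about positive torus knots. Throughout, a \emph{pair} $(p,q)$ consists of two coprime integers, both at least $2$.

\begin{problem}
Which families of knots $D^r(T_{p,q})$ are linearly independent in $\C$?
\end{problem}

Rudolph \cite{Ru} proved that none of these knots is slice. Hedden and Kirk \cite{HK} found infinite independent families with $r=1$, using the instanton method of Furuta \cite{Fu} and Fintushel--Stern \cite{FS}. Park \cite{Pa} proved the independence of the first two doubles of certain torus knots. Pinz\'on-Caicedo \cite[Theorem 7 and Corollary 8]{PC} then stated that the knots $D^{r_i}(T_{p_i,q_i})$, and even their double branched covers, are independent for all $r_i\geq 1$ provided that
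\begin{equation}\label{growth}
p_iq_i(4p_iq_i-1)<p_{i+1}q_{i+1}(p_{i+1}q_{i+1}-1),
\end{equation}
which is equivalent to $p_{i+1}q_{i+1}>2p_iq_i$. Later, Nozaki, Sato and Taniguchi \cite{NST} introduced the invariant $r_0$ and used it to treat the family $\{D(T_{p,q+np})\}_{n\ge0}$. Daemi, Imori, Sato, Scaduto and Taniguchi \cite[Corollary 1.12]{DISST} treated $\{D^r(T_{p,q+np})\}_{n\geq0}$ for each fixed $r$, and So \cite{So} applied $r_0$ to branched covers of other satellites.

This note began as an attempt to simplify the proof in \cite{PC}, and \textbf{it falls short of proving that statement at full strength}. The proof in \cite{PC} relies on a negative definite cobordism which, as Proposition~\ref{error} shows, need not exist when $r_i\ge2$. I know of no other proof of the statement, and of no counterexample. (All references to \cite{PC} are to the arXiv version.) Theorem~\ref{main} establishes the conclusion of \cite{PC} in three cases:
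\begin{enumerate}[(a)]
\item $r_i=1$, under hypothesis \eqref{growth};
\item $r_i$ constant, with $p_{i+1}\ge p_i$ and $q_{i+1}\geq p_i+q_i$;
\item $r_i$ arbitrary, with \eqref{growth} replaced by an inexplicit growth condition that depends on the $r_i$.
\end{enumerate}
Case (a) is due to Hedden and Kirk, and (b) is a modest extension of the results of \cite{NST,DISST} just mentioned. Theorem~\ref{iterates} proves the independence of $\{D^r(T_{2,3})\}_{r\ge1}$, a family that \cite{PC} singles out as beyond its method. As far as I know, (c) and Theorem~\ref{iterates} are new.

Gauge theory enters only through published properties of $r_0$, none of which mentions satellites. Each cobordism we use is a union of $2$-handles attached along small $(-1)$-framed circles, so no Kirby diagrams are needed.

\medskip
\noindent\textbf{Outline:} Section~\ref{sec:covers} puts all the relevant $3$-manifolds in a common form. Section~\ref{sec:gauge} states the obstruction. Section~\ref{sec:cob} builds the cobordisms and explains the error in \cite{PC}. Section~\ref{sec:ind} proves the theorems.

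\section{Satellites and their covers}\label{sec:covers}

Write $\Sigma(K)$ for the double cover of $S^3$ branched over $K$. The assignment $K\mapsto\Sigma(K)$ induces a homomorphism from $\C$ to the group $\Theta^3_{\Z/2}$ of $\Z/2$-homology spheres modulo $\Z/2$-homology cobordism. We use the standard identification \cite{MO}
\begin{equation}\label{half}
\Sigma(D(J))=S^3_{1/2}(J\#J^{\rev}),
\end{equation}
where $J^{\rev}$ is $J$ with its string orientation reversed.

Let $E(K)$ be the exterior of $K$, with meridian $\mu$ and longitude $\lambda$. Given an oriented framed link $L=L_1\cup\dots\cup L_k$ in $S^3$, form
\[
M(L;K_1,\dots,K_k)
\]
by replacing each $N(L_i)$ with $E(K_i)$, gluing $\lambda$ to the meridian of $L_i$ and $\mu$ to its framing curve. If every $K_i$ is the unknot $U$, the result is $S^3$. In general $E(K_i)$ is a homology solid torus in which $\lambda$ bounds. Hence $M$ is an integer homology sphere, and curves in the exterior of $L$ have the same linking numbers in $M$ as in $S^3$. A split link gives a connected sum. If $U_f$ is the unknot with framing $f$, its exterior is a solid torus whose meridian is glued to $\mu-f\lambda$. Thus
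\begin{equation}\label{unknot}
M(U_{-n};K)=S^3_{1/n}(K)\qquad(n\in\Z),
\end{equation}
where $S^3_{1/0}(K)=S^3$.

\begin{proposition}\label{forms}
Let $r,n\geq1$. The following hold for all knots $K$ and $K'$, with links that do not depend on $K$ or $K'$.
\begin{enumerate}[(a)]
\item $\Sigma(D^r(K))=M(L_r;K,K)$ for a framed two-component link $L_r$.
\item $S^3_{1/n}(K\#K')=M(H_n;K,K')$, where $H_n$ is the torus link $T_{2,-2n}$ with both framings $-n$.
\item $S^3_{1/n}(D(K))=M(\eta_n;K)$, where $\eta_n$ is a $0$-framed knot that can be unknotted by one crossing change.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D^r\sqcup\eta$ be the link that defines the $r$-th double, with $\eta$ given framing $0$. Its components are unknotted and have linking number zero, and $D^r(K)$ is the curve $D^r$ viewed in $M(\eta;K)=S^3$.

(a) The double cover of $S^3$ branched over $D^r$ is $S^3$. Since the linking number vanishes, $\eta$ lifts to a framed two-component link $L_r$. For the same reason, the cover branched over $D^r(K)$ is trivial over $E(K)$.

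(b) View $E(U)$ as $S^1\times D^2$, with fibre $\mu$. Replacing neighbourhoods of two fibres by $E(K)$ and $E(K')$, with their meridians glued to the fibre direction, gives $E(K\#K')$. In \eqref{unknot} the two fibres become framed parallel copies of $U_{-n}$, and these form $H_n$.

(c) Take $r=1$. Performing $1/n$-surgery on the unknot $D^1$ returns $S^3$ and turns $\eta$ into a knot $\eta_n$, still $0$-framed because the linking number is zero. The Whitehead link is symmetric, so $\eta$ is a Whitehead pattern in the solid torus $E(D^1)$. Hence $\eta_n$ is a twisted double of the unknot, and changing a crossing of its clasp unknots it.
\end{proof}

\section{The 4-dimensional obstruction}\label{sec:gauge}

For oriented integer homology spheres, write $Y\preceq Y'$ if there is a smooth, compact, connected, negative definite $4$-manifold $W$ with $\partial W=-Y\sqcup Y'$ and $H_1(W;\Z)=0$. Write $Y\prec Y'$ if $W$ can be chosen simply connected. The relation $\preceq$ is transitive, and $Y\preceq Y'$ implies $-Y'\preceq-Y$ by way of the same $W$. Attaching a $2$-handle to $I\times Y$ along a $(-1)$-framed knot shows that $Y\preceq Y'$, where $Y'$ is the result of the surgery.

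The invariant $r_0(Y)\in(0,\infty]$ of \cite{NST} is defined from the Chern--Simons filtration on instanton Floer homology. We call it $\rho(Y)$, since the letter $r$ is in use.

\begin{theorem}[\cite{NST,DISST}]\label{rho}
The invariant $\rho$ has the following properties.
\begin{enumerate}[(1)]
\item It is unchanged by rational homology cobordism, and $\rho(S^3)=\infty$.
\item If $Y\preceq Y'$, then $\rho(Y)\le\rho(Y')$. If $Y\prec Y'$ and $\rho(Y')<\infty$, then $\rho(Y)<\rho(Y')$.
\item $\rho(Y\#Y')\ge\min\{\rho(Y),\rho(Y')\}$.
\item $\rho(S^3_{1/n}(T_{p,q}))=1/\big(4pq(npq-1)\big)$ for $n\ge1$.
\item $\rho(S^3_1(K))<\infty$ if $K$ is quasipositive and not slice.
\end{enumerate}
\end{theorem}

Items (1)--(3) are contained in \cite[Theorems 1.1 and 5.15]{NST}. Item (4) is \cite[Corollary 1.4]{NST}, because $S^3_{1/n}(T_{p,q})=-\Sigma(p,q,npq-1)$. For (5), the Fr{\o}yshov invariant of $S^3_1(K)$ is negative by \cite[Corollary 1.2 and Theorem 1.5]{DISST}, and this makes $\rho$ finite by \cite[Corollary 1.3]{NST}.

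By \cite{Ru}, nontrivial strongly quasipositive knots are not slice, and this class of knots is closed under $D$. It contains the knots $T_{p,q}$, so (5) applies to every $D^r(T_{p,q})$ with $r\ge0$. We also record a consequence of (1) and (2):
\begin{equation}\label{infty}
Y\preceq S^3\quad\Longrightarrow\quad\rho(-Y)=\infty .
\end{equation}

The next lemma is the independence criterion of \cite{NST} in abstract form.

\begin{lemma}\label{criterion}
Let $G$ be an abelian group, and let $w\colon G\to[0,\infty]$ satisfy $w(0)=\infty$ and $w(x+y)\ge\min\{w(x),w(y)\}$. Suppose that $w(-x_i)=\infty$ for all $i$, and that the values $w(x_i)$ are finite and distinct. Then the $x_i$ are linearly independent.
\end{lemma}

\begin{proof}
Suppose that $\sum c_ix_i=0$ is a nontrivial relation. Among the indices with $c_i\neq0$, let $j$ minimize $w(x_j)$. We may assume $c_j>0$. Then
\[
x_j=(c_j-1)(-x_j)-\sum_{i\ne j}c_ix_i
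\]
writes $x_j$ as a finite sum of elements on which $w$ exceeds $w(x_j)$. This is a contradiction.
\end{proof}

\section{Cobordisms}\label{sec:cob}

Every crossing of a link diagram is a left-handed half twist about one of two perpendicular axes. A small circle around both strands, encircling that axis, will be called the \emph{crossing circle}. Doing $(-1)$-surgery on it returns $S^3$ and inserts a right-handed full twist, so it changes the crossing. It also raises the framing of each component by the square of the linking number of that component with the circle. If the strands lie on different components, both linking numbers are $\pm1$. At a self-crossing, the linking number is $0$ if the crossing is positive and $\pm2$ if it is negative.

We apply this move first to the link in $M(L;K_1,\dots,K_k)$, and then to the knots. Part (a) of the next lemma appears in \cite{NST}, and (b) is a case of a cobordism of Owens and Strle \cite{OwS}. Part (c) uses the same twist at a clasp as the positive definite cobordisms of \cite{PC17,PC}.

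\begin{lemma}\label{link}
For all knots $K,K'$ and all $n\geq1$:
\begin{enumerate}[(a)]
\item $S^3_{1/n}(K)\prec S^3_{1/(n-1)}(K)$, and consequently $S^3_{1/n}(K)\preceq S^3$;
\item $S^3_{1/(2n)}(K)\#S^3_{1/(2n)}(K')\preceq S^3_{1/n}(K\#K')$;
\item $S^3_{1/4}(K)\preceq S^3_{1/n}(D(K))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $(-1)$-surgery on an unknot $\delta$ disjoint from $L$ turns the framed link $L$ into $L'$. The framing of $\delta$ is also $-1$ in $M(L;K_1,\dots,K_k)$, so
\[
M(L;K_1,\dots,K_k)\preceq M(L';K_1,\dots,K_k).
\]
We use this together with \eqref{unknot} and Proposition~\ref{forms}.

(a) Let $\delta$ be a meridian of $U_{-n}$, which the surgery turns into $U_{-(n-1)}$. Since $\delta$ is parallel to $\lambda$, the fundamental group of the cobordism is $\pi_1E(K)/\langle\!\langle\mu\lambda^n,\lambda\rangle\!\rangle$. This group is trivial because $\mu$ normally generates $\pi_1E(K)$.

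(b) The link $T_{2,-2n}$ arises from the unlink by $n$ crossing changes between different components. Each raises both framings by one. If we start with framings $-2n$, we arrive at $H_n$.

(c) The knot $\eta_n$ arises from the unknot by one crossing change, which raises the framing by $0$ or $4$. So $M(\eta_n;K)$ dominates either $M(U_0;K)=S^3$ or $M(U_{-4};K)=S^3_{1/4}(K)$ in the relation $\preceq$. By (a), the claim follows in both cases.
\end{proof}

The first half of the next lemma goes back to Cochran and Gompf \cite{CG}. The second half, and its application to a full twist in Lemma~\ref{torus}, follow \cite{NST}.

\begin{lemma}\label{companion}
If $K'$ is obtained from $K$ by changing positive crossings, then
\[
M(L;K,\dots,K)\preceq M(L;K',\dots,K').
\]
If the crossing circles normally generate the commutator subgroup of $\pi_1E(K)$, then $\preceq$ can be replaced by $\prec$.
\end{lemma}

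\begin{proof}
Attach $(-1)$-framed $2$-handles along the crossing circles in each copy of $E(K)$. The circles form an unlink and are null-homologous in $E(K)$. Hence their linking matrix in $M$ is $-I$, and the surgery turns $E(K)$ into $E(K')$ while preserving $\mu$ and $\lambda$. This proves the first claim.

The fundamental group of the cobordism is the quotient of $\pi_1M$ by the circles. Under the second hypothesis, this quotient replaces each $\pi_1E(K)$ by its abelianization, which is $\pi_1E(U)$ with the same peripheral map. By van Kampen's theorem the result is $\pi_1M(L;U,\dots,U)=\pi_1S^3=1$.
\end{proof}

\begin{lemma}\label{torus}
Let $(p,q)$ and $(p',q')$ be pairs with $p'\ge p$ and $q'\geq p+q$. Then for every $r\ge1$,
\[
\Sigma(D^r(T_{p',q'}))\preceq\Sigma(D^r(T_{p,p+q}))\prec\Sigma(D^r(T_{p,q})).
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{forms}(a) and Lemma~\ref{companion}, it is enough to find suitable crossing changes.

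Feller \cite[Theorem 2]{Fe} proved that if $a'\ge a$ and $b'\ge b$, then $T_{a',b'}$ can be turned into $T_{a,b}$ by $u(T_{a',b'})-u(T_{a,b})$ crossing changes, where $u$ is the unknotting number. The invariant $\tau$ equals $u$ on positive torus knots. A crossing change lowers $\tau$ by at most one, and can lower it only if the crossing is positive \cite{OS4}. So all of Feller's changes are made at positive crossings, which gives the first relation.

The knot $T_{p,p+q}$ is the closure of $\Delta^2(\sigma_1\cdots\sigma_{p-1})^q$, where
\[
\Delta^2=\prod_{k=1}^{p-1}(\sigma_k\cdots\sigma_1)(\sigma_1\cdots\sigma_k).
\]
In the $k$-th factor, one strand crosses $k$ others and comes back. It passes over them on one leg and under them on the other. Change the $k$ crossings at which it passes over. Every factor becomes trivial, and we obtain $T_{p,q}$.

For $k=p-1$, the overpassing leg is a single Wirtinger arc $y$, and it crosses arcs $x_1,\dots,x_{p-1}$. These $p$ arcs meet one level of the braid, so they generate the knot group. The corresponding crossing circles are conjugate to $(yx_j^{-1})^{\pm1}$. Killing them makes the group cyclic, so the crossing circles normally generate the commutator subgroup.
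\end{proof}

We now turn to the step of \cite{PC} that fails. Lemma 4 there asserts a negative definite cobordism from the splice of any two knots $K_0,K_1$ to $S^3_1(K_0)\#S^3_1(K_1)$. Theorem 5(a) there deduces one from $\Sigma(D^r(T_{p,q}))$ to $S^3_1(T_{p,q})$, and the proof of the main theorem depends on it.

\begin{proposition}\label{error}
The first cobordism does not exist for $K_0=T_{2,3}$ and $K_1=U$. The second does not exist for $(p,q)=(2,11)$ and any $r\ge2$, with either orientation of the cover.
\end{proposition}

\begin{proof}
A negative definite cobordism from $Y$ to $Y'$ forces $d(Y)\le d(Y')$, where $d$ is the correction term of \cite{OSd}. For $n\ge1$ we have $d(S^3_{1/n}(K))=-2V_0(K)$ \cite{NW}. Here $0\le V_0(K)\le g(K)$, and $V_0(T_{2,2k+1})=\lceil k/2\rceil$.

In the first case the splice is $S^3$, and we would get $0\le-2$. In the second case $J=D^{r-1}(T_{2,11})$ has genus one, so \eqref{half} gives $|d(\Sigma(D(J)))|\le4$. But $d(S^3_1(T_{2,11}))=-6$.
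\end{proof}

The cause is a sign. The $(-1)$-framed circle that separates the two halves of the splice diagram has framing $-1+2$ in the splice, rather than $-1-2$, so its trace is positive definite.

\section{Independence}\label{sec:ind}

We apply Lemma~\ref{criterion} twice, first to the covers and then to the knots themselves.

\begin{theorem}\label{main}
There is a function $\Phi\colon\mathbb N^2\to\mathbb N$ with the following property. Let $(p_i,q_i)$ be pairs and let $r_i\geq1$. Then the manifolds $\Sigma(D^{r_i}(T_{p_i,q_i}))$ are independent in $\Theta^3_{\Z/2}$ in each of these cases:
\begin{enumerate}[(a)]
\item $r_{i+1}=1$ and \eqref{growth} holds, for all $i\ge1$;
\item $r_{i+1}=r_i$, $p_{i+1}\ge p_i$ and $q_{i+1}\ge p_i+q_i$, for all $i\ge1$;
\item $p_{i+1}q_{i+1}>\Phi\big(p_iq_i,\max\{r_1,\dots,r_{i+1}\}\big)$, for all $i\geq1$.
\end{enumerate}
\end{theorem}

\begin{proof}
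Put $J=D^{r-1}(T_{p,q})$, $Y=\Sigma(D(J))$ and $f_r(p,q)=\rho(Y)$. The knot $J^{\rev}$ can be unknotted by changing positive crossings: use a positive diagram if $r=1$, and the clasp otherwise. So \eqref{half} and Lemmas~\ref{link} and~\ref{companion} give
\[
S^3_{1/4}(J)\#S^3_{1/4}(J)\preceq Y\preceq S^3_{1/2}(J)\preceq S^3_1(J)\preceq S^3 .
\]
Repeated use of Lemma~\ref{link}(c) also gives $S^3_{1/4}(T_{p,q})\preceq S^3_{1/4}(J)$. By Theorem~\ref{rho} and \eqref{infty},
\begin{equation}\label{bounds}
\rho(-Y)=\infty,\qquad
\frac1{4pq(4pq-1)}\le f_r(p,q)<\infty,\qquad
f_1(p,q)\le\frac1{4pq(2pq-1)}.
\end{equation}
Lemma~\ref{torus} and Theorem~\ref{rho}(2) now show that
\begin{equation}\label{strict}
f_r(p',q')<f_r(p,q)\qquad\text{whenever }p'\ge p\text{ and }q'\ge p+q .
\end{equation}

By Theorem~\ref{rho}(1) and (3), $\rho$ satisfies the hypotheses of Lemma~\ref{criterion} on the subgroup of $\Theta^3_{\Z/2}$ represented by integer homology spheres. So it suffices to show that the numbers $f_{r_i}(p_i,q_i)$ are distinct. In case (a) they decrease strictly by \eqref{bounds}. In case (b) they decrease strictly by \eqref{strict}.

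For (c), we first claim that each $f_r$ is finite-to-one. Suppose that infinitely many pairs share a value. Since $T_{p,q}=T_{q,p}$, we may consider only those with $p<q$. Choose one of them, $(p,q)$, with $p$ least. The second entries are unbounded, so another of them has $p'\ge p$ and $q'\ge p+q$. This contradicts \eqref{strict}.

For given $N$ and $R$, there are finitely many values $f_r(p,q)$ with $pq\le N$ and $r\le R$. By the claim, we can choose $\Phi(N,R)\ge N$ so that none of them equals $f_{r'}(p',q')$ when $r'\le R$ and $p'q'>\Phi(N,R)$. Under hypothesis (c) the products $p_iq_i$ increase, and so each $f_{r_{i+1}}(p_{i+1},q_{i+1})$ differs from all the earlier values.
\end{proof}

The missing step toward the statement of \cite{PC} is now visible. It would be enough to know that \eqref{growth} alone makes the numbers $f_{r_i}(p_i,q_i)$ distinct. I cannot prove this, even for constant $r_i\ge2$. When the $r_i$ are bounded, the claim above does show that every infinite family of distinct torus knots has an infinite subfamily for which the conclusion holds. Since $\Sigma$ is a homomorphism, the cases that we have proved pass to knots.

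\begin{cor}
In each of the cases (a), (b) and (c) of Theorem~\ref{main}, the knots $D^{r_i}(T_{p_i,q_i})$ are independent in $\C$.
\end{cor}

To tell different numbers of iterations apart, we replace the branched cover by a limit of surgeries.

\begin{theorem}\label{iterates}
If $K$ is a nontrivial strongly quasipositive knot, such as a positive torus knot, then $\{D^r(K)\}_{r\ge1}$ is independent in $\C$.
\end{theorem}

\begin{proof}
For a knot $J$ define
\[
v(J)=\inf_{n\ge1}\rho\big(S^3_{1/n}(J)\big)\in[0,\infty].
\]
Concordant knots have homology cobordant surgeries, so $v$ is a function on $\C$, and $v(U)=\infty$. By Lemma~\ref{link}(b) and Theorem~\ref{rho}(2) and (3),
\[
v(J\#J')\ge\min\{v(J),v(J')\}.
\]

Let $J_r=D^r(K)$. Changing a positive crossing of the clasp unknots $J_r$, so $S^3_{-1/n}(J_r)\preceq S^3$ by \eqref{unknot} and Lemma~\ref{companion}. Since $S^3_{1/n}(-J_r)=-S^3_{-1/n}(J_r)$, it follows from \eqref{infty} that $v(-J_r)=\infty$.

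By Lemma~\ref{link}(a) and Theorem~\ref{rho}(2) and (5), the numbers $\rho(S^3_{1/n}(J_r))$ are finite and strictly decreasing in $n$. In particular $v(J_r)<\infty$. Lemma~\ref{link}(c) holds for every $n$, so
\[
v(J_{r+1})\ \ge\ \rho\big(S^3_{1/4}(J_r)\big)\ >\ \rho\big(S^3_{1/5}(J_r)\big)\ \ge\ v(J_r).
\]
The values $v(J_r)$ are therefore finite and distinct, and Lemma~\ref{criterion} applies.
\end{proof}

\end{document}
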